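```latex
\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Dom}{\operatorname{Dom}}

\title[Condition R and global regularity]{On Condition R and global
regularity of the $\dbar$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $n\geq4$ we construct a smooth bounded pseudoconvex domain in $\C^n$
whose Bergman projection preserves smoothness up to the boundary, while its
$\dbar$-Neumann operator on $(0,1)$-forms does not. Thus Condition R is
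strictly weaker than global regularity of the $\dbar$-Neumann problem.
\end{abstract}
\maketitle

Let $\Omega\subset\C^n$ be a smooth bounded pseudoconvex domain. We write $P_q$
for the orthogonal projection of $L^2_{(0,q)}(\Omega)$ onto the $\dbar$-closed
forms, and $N_q$ for the inverse of $\dbar\dbar^*+\dbar^*\dbar$ on
$(0,q)$-forms, $q\geq1$. An operator is \emph{globally regular} if it preserves
smoothness on $\overline\Omega$. The domain satisfies \emph{Condition R} if the
Bergman projection $P_0$ is globally regular. Bell and Ligocka \cite{BL80}
proved that biholomorphisms between such domains extend smoothly to the
boundary. Background can be found in \cite{BS99,Str10}.

Since $P_0=I-\dbar^*N_1\dbar$, global regularity of $N_1$ implies Condition R.
In the other direction one has the following result of \cite{BS90}.

\begin{theorem*}[Boas--Straube]
On a smooth bounded pseudoconvex domain, $N_q$ is globally regular if and only
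if $P_{q-1}$, $P_q$ and $P_{q+1}$ are.
\end{theorem*}

In $\C^2$ the projections $P_1$ and $P_2$ are always globally regular, so there
Condition R is equivalent to global regularity of $N_1$. In higher dimensions
the theorem leaves open whether $P_0$ alone decides the matter, and we know of
no answer in the literature. The worm domains of Diederich and Forn{\ae}ss
\cite{DF77} do not provide one, because the irregularity found on them by
Barrett \cite{Bar92} and Christ \cite{Chr96}, and on their higher dimensional
versions in \cite{BaS12}, already affects $P_0$. We show that the answer is
negative. Below, $W^\eps$ denotes the $L^2$-Sobolev space of order $\eps$.

\begin{theorem}\label{ThmMain}
Let $n\geq4$ and $\eps>0$. There is a smooth bounded pseudoconvex domain
$\Omega\subset\C^n$ that satisfies Condition R and carries a form
$f\in C^\infty_{(0,1)}(\overline\Omega)$ with
$P_1f\notin W^\eps_{(0,1)}(\Omega)$.
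\end{theorem}

The identities $P_1f=\dbar\dbar^*N_1f=f-\dbar^*N_2\dbar f$ give the following.

\begin{corollary}
On the domain of Theorem \ref{ThmMain} the Bergman projection is globally
regular, but neither $N_1$ nor $N_2$ is.
\end{corollary}

Our method does not reach $n=3$; see Remark \ref{RemThree}.

\begin{remark}
Our question is suggested by a result of \c{C}elik and \c{S}ahuto\u{g}lu \cite{CS12}.
They separated compactness of Hankel operators from compactness of $N_1$ by
cutting a hole that only one of the two problems notices. Holomorphic functions
extend across the hole, while $N_1$ can be localized to a Levi-flat piece of
its boundary. The price is the loss of pseudoconvexity.

Our domain is pseudoconvex, with a hole in a complex surface $\Sigma$ that
lies in $b\Omega$, and the two problems have the opposite roles. At distance
$e^{-T}$ from $\Sigma$ the domain imposes a weight $|\zeta|^{-2(n-3)\sqrt T}$,
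where $\zeta$ vanishes in the hole. The Bergman space splits according to the
powers of $\zeta$, and the weight pushes each summand to the edge of $\Sigma$
for all $T$ outside a short range. This yields Condition R. The projection
$P_1$ is governed instead by a Dirichlet problem on $\Sigma$, which hardly
notices a small hole near the edge.
\end{remark}

\begin{remark}
Several other ingredients are borrowed. The rescaling and the Fourier analysis
of the limit domain follow Kiselman \cite{Kis91} and Barrett \cite{Bar92}.
Passing from there to irregularity in $C^\infty$ through a nonresonant exponent
is Christ's strategy \cite{Chr96}; we replace his a priori estimates by a
blow-up argument of a kind familiar in elliptic theory. The proof of Condition
R is modeled on the commutator and weight arguments of \cite{BS91,BC00}, and it
uses symmetries as in \cite{Bar82}. Magnetic flux through small holes was used
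in the $\dbar$-Neumann problem by Christ and Fu \cite{CF05}. That the flux
loses its effect on eigenvalues as the pole approaches the boundary is known
from \cite{BNNT14}. For a recent construction showing that a complex curve in
the boundary need not obstruct compactness, see \cite{WYZ26}.
\end{remark}

\section*{Proof of Theorem \ref{ThmMain}}

For a form $u=\sum u_jd\bar Z_j$, or a vector $(u_j)$, we put
\[\partial\phi(u)=\sum\phi_{Z_j}u_j,\qquad
\Lv_\phi(u)=\sum\phi_{Z_j\bar Z_k}u_j\bar u_k,\qquad
Q(u)=\|\dbar u\|^2+\|\dbar^*u\|^2.\]
We use the following facts about a smooth bounded pseudoconvex domain $\Omega$
with defining function $\rho$ (see \cite[Chapter 2]{Str10}). Forms smooth on
$\overline\Omega$ are dense in $\Dom(Q)=\Dom(\dbar)\cap\Dom(\dbar^*)$. They
satisfy $\|u\|^2\lesssim Q(u)$ and
\begin{equation}\label{MK}
Q(u)=\sum_{j,k}\|\partial u_j/\partial\bar Z_k\|^2
+\int_{b\Omega}\Lv_\rho(u)\frac{dS}{|\nabla\rho|}.
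\end{equation}
If $\phi\in C^2(\Omega)$ is plurisubharmonic and $0\leq\phi\leq1$, then
\begin{equation}\label{Catlin}
\int_\Omega\Lv_\phi(u)\leq e\,Q(u),\qquad u\in\Dom(Q).
\end{equation}
No boundary regularity of $\phi$ is needed in \eqref{Catlin}, by the exhaustion
argument of \cite{Str97}.

We may assume that $\eps\leq1/8$. Set
\[\ell=2/\eps,\qquad d=n-3,\qquad \mathcal R=(-\ell,\ell)\times(1,2).\]
The coordinates in $\C^n$ are $(w,z,\eta,v)$ with $v\in\C^d$. Given a M\"obius
map $\zeta=\zeta(\eta)$ and a function $\mu$ on $\R^2$, let $x=\log|z|^2$,
$y=\log|\zeta|^2$, and
\[\Sigma=\{(z,\eta):\mu(x,y)<0\},\qquad
\Sigma'=\{(x,\eta)\in\R\times\C:\mu(x,y)<0\}.\]
For $\kappa\in\R$ let $H_\kappa$ be the self-adjoint operator on $L^2(\Sigma')$
defined by the form
\[\mathcal E_\kappa(F)=\int_{\Sigma'}|F_x|^2
+e^x\left|F_\eta-\tfrac\kappa2y_\eta F\right|^2,\qquad F\in W^1_0(\Sigma').\]
The first lemma chooses the hole.

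\begin{lemma}\label{LemGap}
One can choose $\zeta$, a smooth function $\mu$ whose Hessian is at least the
identity, and $s\in(0,\eps)$ so that
\begin{itemize}
\item[i.] $\zeta$ maps a disc onto $\{|\zeta|<e\}$, and
$\{\mu\leq0\}\subset\mathcal R$;
\item[ii.] for every $\kappa\in\R$, the number $s^2$ lies strictly between the
first and second eigenvalues of $H_\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e_1<e_2$ be the first two Dirichlet eigenvalues of $\mathcal E_0$ on the
cylinder $(-\ell,\ell)\times\{|\eta|<R\}$. As $R\to\infty$ we have
$e_1\to(\pi/2\ell)^2<\eps^2$. Fix $R$ and $s\in(0,\eps)$ with $e_1<s^2<e_2$,
and a test function $F_0$ on the cylinder with
$\mathcal E_0(F_0)<s^2\|F_0\|^2$.

For small $\delta>0$ choose $\zeta$ mapping $\{|\eta|<R\}$ onto $\{|\zeta|<e\}$
so that the hole $\{y\leq1\}$ lies in $\{|\eta-R|<\delta\}$. With
$\vartheta=\arg\zeta$ we have, locally,
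\[\partial_\eta-\tfrac\kappa2y_\eta
=e^{i\kappa\vartheta}\partial_\eta e^{-i\kappa\vartheta}.\]
Integration by parts therefore gives, for fixed $x$,
\[4\int\left|F_\eta-\tfrac\kappa2y_\eta F\right|^2
=\int|\nabla F-i\kappa F\nabla\vartheta|^2\geq\int\big|\nabla|F|\big|^2.\]
By Hardy's inequality on the disc,
$\|F/(\eta-R)\|^2\leq C\mathcal E_\kappa(F)$, where $C$ depends only on $\ell$.

Let $\chi$ be $0$ for $|\eta-R|\leq\delta$, $1$ for $|\eta-R|\geq\sqrt\delta$,
and linear in $\log|\eta-R|$ in between. Then, as $\delta\to0$,
\[\mathcal E_\kappa(\chi F)\leq(1+o(1))\mathcal E_\kappa(F),\qquad
\|F-\chi F\|^2\leq o(1)\mathcal E_\kappa(F),\]
uniformly in $\kappa$ and in $\mu$ satisfying i. The function $\vartheta$ is
single valued on $\{|\eta|<R,\ |\eta-R|>\delta\}$, and
$\mathcal E_0(e^{-i\kappa\vartheta}\chi F)=\mathcal E_\kappa(\chi F)$. If the
second eigenvalue of $H_\kappa$ were at most $s^2$, the min-max principle would
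give $e_2\leq s^2+o(1)$. Fix $\delta$ so small that this is impossible and that
$|\eta-R|>\delta$ on the support of $F_0$.

Finally, take
$\mu=C\big((x/\ell)^{2m}+(2y-3)^{2m}-\frac12\big)+x^2+y^2$, with $m$ and then
$C$ so large that $\Sigma'$ contains the support of $F_0$. The test function
$e^{i\kappa\vartheta}F_0$ shows that the first eigenvalue is less than $s^2$.
\end{proof}

We fix these choices. Note that $\Sigma$ is a smooth bounded strictly
pseudoconvex domain in $\C^2$. Put
\[c=e^{ix},\qquad\omega=w-c,\qquad r=-\frac{\log|v|^2}{y},\qquad
B=36\ell^2+5.\]
For a large constant $A$ let $E=E_1+E_2$, where
\[E_1=Ae^{-1/\mu},\qquad E_2=A\exp(3x^2+By-r^2),\]
with $E_1=0$ where $\mu\leq0$ and $E_2=0$ where $v=0$. Both functions are
smooth for $(x,y)\in\mathcal R$, $|v|<1$. Our domain is
\[\Omega=\{(w,z,\eta,v):(x,y)\in\mathcal R,\ |v|<1,\ \rho<0\},\qquad
\rho=|\omega|^2+E-1.\]
We denote by $D$ the same domain in the coordinates $(w,z,\zeta,v)$, with the
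Euclidean metric of those coordinates. Lemmas \ref{LemLevi} and \ref{LemBand}
hold for both $\Omega$ and $D$, with the same proofs.

\begin{lemma}\label{LemLevi}
For large $A$, the set $\Omega$ is a smooth bounded pseudoconvex domain, and
complex tangent vectors $u$ satisfy
\begin{equation}\label{Levi}
|w|^2|\partial x(u)|^2\leq5\Lv_\rho(u).
\end{equation}
At each boundary point one of $\omega\rho_w$, $z\rho_z$, $\zeta\rho_\zeta$,
$v_i\rho_{v_i}$ is nonzero.
\end{lemma}

\begin{proof}
Where $E\leq1$ we have $\mu\leq1/\log A$ and $r^2\geq\log A$. Hence
$\{\rho\leq0\}$ is compact in the region $(x,y)\in\mathcal R$, $|v|<1$.
Shrinking $\omega$ and $v$ to $0$ shows that $\Omega$ is connected. If
$\omega\neq0$ then $\omega\rho_w\neq0$, and if $v\neq0$ then
$\sum v_i\rho_{v_i}>0$. At the remaining boundary points $E_1=1$, so
$d\mu\neq0$. This proves the last assertion and the smoothness of $b\Omega$.

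Write $X=\partial x(u)$, $Y=\partial y(u)$, and suppress $u$. By continuity we
may assume that $v\neq0$. We claim that $g=\log E_i$ satisfies
\begin{equation}\label{logE}
\Lv_g+\tfrac12|\partial g|^2\geq4|X|^2\quad\text{where }0<E_i\leq1.
\end{equation}
For $i=1$ the left side is
$\mu^{-2}\Lv_\mu+(\frac12\mu^{-4}-2\mu^{-3})|\partial\mu|^2$, and $\mu\leq1/4$
suffices. For $i=2$ put $G=\partial(r^2)=6xX+BY-\partial g$. Since $-yr$ is
plurisubharmonic and $y$ is pluriharmonic,
\[\Lv_g\geq6|X|^2-\frac{|G|^2}{2r^2}+\frac2y\re(Y\bar G).\]
The last term is at least $B|Y|^2-12\ell|X||Y|-2|Y||\partial g|$. Therefore
\[\Lv_g+\tfrac12|\partial g|^2\geq5|X|^2+|Y|^2+\tfrac14|\partial g|^2
-\frac{|G|^2}{2\log A},\]
which gives \eqref{logE} for large $A$. By \eqref{logE} and the Cauchy--Schwarz
inequality, $\Lv_E\geq|\partial E|^2/(2E)+4E|X|^2$.

Locally let $\theta=2\arg z$. Then
$e^\theta\rho=|wz^{-i}|^2-2\re(wz^{-2i})+e^\theta E$. On complex tangent
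vectors this yields
\begin{align*}
\Lv_\rho&\geq|u_w-iwX|^2+\Lv_E-2|X||\partial E|+E|X|^2\\
&\geq|u_w-iwX|^2+\tfrac14|\partial E|^2+E|X|^2.
\end{align*}
Tangency means that $\bar\omega(u_w-iwX)+i\omega\bar wX+\partial E=0$. Together
with $|\omega|^2+E=1$ and $|w|\leq2$, this implies \eqref{Levi}.
\end{proof}

On $\Omega$ we have $\re(w\bar c)>0$. So there is a holomorphic branch of
$\log w$ for which the pluriharmonic function $h=\im\log w-x$ satisfies
$|h|<\pi/2$. The inequality $\rho<0$ reads
\begin{equation}\label{polar}
E<|w|(2\cos h-|w|).
\end{equation}
Moreover, $\overline\Omega\cap\{w=0\}=\{0\}\times\overline\Sigma\times\{0\}$.

\begin{lemma}\label{LemBand}
Let $\phi=\mu(x,y)$ or $\phi=|v|^2$. For every $M>0$ there is $\nu\in(0,1/2)$
such that
\[\int_{\{|w|\leq\nu,\ \phi\geq-1/M\}}\Lv_\phi(u)\leq\frac{e^4}{M}Q(u),
\qquad u\in\Dom(Q).\]
\end{lemma}

\begin{proof}
With $a=1/(\ell+2)$ we have $\re w^a\geq|w|^a/2$ on $\Omega$. Since $\phi\leq0$
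on $\overline\Omega\cap\{w=0\}$, the function
$\Phi=\exp(M\phi-K\re w^a-1)$ is at most $1$ for large $K$. It satisfies
$\Lv_\Phi\geq M\Phi\Lv_\phi$, and $\Phi\geq e^{-3}$ where $\phi\geq-1/M$ and
$K|w|^a\leq1$. Now apply \eqref{Catlin}.
\end{proof}

We prove Condition R on $D$, which is invariant under separate rotations of
$z$, $\zeta$ and the $v_i$. For $l\in\mathbb Z$ and a multi-index $\gamma$ put
$k=|\gamma|+d$. Let $\mathcal H=\mathcal H_{l,\gamma}$ be the space of
functions in $L^2(D)$ of the form
\[g=\zeta^{l-1}v^\gamma\sum_{j\geq0}g_j(z)\omega^j.\]
These are the functions that are holomorphic in $(w,\zeta,v)$ and transform
like $\zeta^{l-1}v^\gamma$ under rotations of $\zeta$ and the $v_i$. The terms
of the series are orthogonal on each disc $|\omega|^2<1-E$. For
$g,b\in\mathcal H$ with $b_0=0$ we write $Lg=b$ if
$\dbar g=(b/\omega)\dbar c$, that is, if
\begin{equation}\label{system}
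\partial_{\bar z}g_{j-1}=c_{\bar z}\,(jg_j+b_j),\qquad j\geq1,
\end{equation}
in the sense of distributions. Given $C\geq1$, call $j$ \emph{good} if
\[j\geq Ck\quad\text{and}\quad\left|\sqrt{\log(j/k)}-l/k\right|\geq C.\]
Let $\mathcal H'\subset\mathcal H$ consist of the series in which only good $j$
occur.

\begin{lemma}\label{LemSolve}
For every $\delta>0$ there is $C$, independent of $l$ and $\gamma$, for which
$L$ has a right inverse $S:\mathcal H'\to\mathcal H$ of norm at most $\delta$.
\end{lemma}

\begin{proof}
It is enough to treat finite sums $b\in\mathcal H'$ whose coefficients are test
functions, because these are dense and \eqref{system} passes to limits. The
form $\beta=(b/\omega)\dbar c$ is then smooth on $\overline D$ and
$\dbar$-closed, and $Sb=\dbar^*N_1\beta$ belongs to $\mathcal H$. Since
$\|Sb\|^2=\langle\beta,N_1\beta\rangle=Q(N_1\beta)$, it suffices to prove
\begin{equation}\label{dual}
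|\langle\beta,u\rangle|=\left|\int_D\frac b\omega\,c\bar X\right|
\leq\delta\|b\|Q(u)^{1/2},\qquad X=\partial x(u),
\end{equation}
for smooth $u\in\Dom(Q)$. Take $M$ large and $\nu$ from Lemma \ref{LemBand} for
$\phi=\mu$. Let $\chi(w)$ be a cutoff function equal to $0$ for
$|w|\leq\nu/2$ and to $1$ for $|w|\geq\nu$. We split the integral into three
parts.

First consider $\chi X$. Let $G$ be the series with coefficients $b_j/j$. Then
$G_w=b/\omega$, $\|G\|\leq\|b\|/C$, and
\[\int_{bD}|\omega G|^2\frac{dS}{|\nabla\rho|}
=\int_D\partial_w(\omega|G|^2)=\langle G+b,G\rangle\leq\frac2C\|b\|^2.\]
Integrate by parts in $w$, noting that $\rho_w=\bar\omega$. By \eqref{MK} and
\eqref{Levi}, both $\|\partial_{\bar w}(\chi X)\|$ and $\|\chi X\|_{L^2(bD)}$
are at most $C_\nu Q(u)^{1/2}$. So this part is
$O(C_\nu C^{-1/2})\|b\|Q(u)^{1/2}$.

On the support of $1-\chi$ we have $|\omega|\geq1/2$. By Lemma \ref{LemBand},
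the contribution of $(1-\chi)X$ from $\{\mu\geq-1/M\}$ is at most
$2e^2M^{-1/2}\|b\|Q(u)^{1/2}$.

It remains to show, for fixed $M$, that the fraction of $\|b\|^2$ carried by
$\{\mu\leq-1/M\}$ tends to $0$ as $C\to\infty$. Fix $z$ and a good $j$. Where
$\mu\leq0$, the distribution of $|\zeta^{l-1}v^\gamma\omega^j|^2$ in the
variable $y$ has density proportional to
\[I(y)=ye^{ly}\int_0^\infty e^{-kyr}(1-E_2)_+^{j+1}\,dr.\]
Let $r_0=\sqrt{\log(j/k)}$, and note that $e^{-r^2}\leq E_2\leq C_1e^{-r^2}$.
For large $C$ we have $r_0\geq3$ and $C_1k/j\leq1/2$. Then
$(1-E_2)^{j+1}\geq e^{-4C_1k}$ for $r\geq r_0$, whereas for $r\leq r_0$
\[(1-E_2)_+^{j+1}\leq\exp\big(-ke^{r_0^2-r^2}\big)\leq e^{-3k(r_0-r)}.\]
Consequently
\[e^{-(4C_1+2)k}\leq I(y)\,e^{-(l-kr_0)y}\leq4.\]
Choose $y_0>0$ so that $\mu(x,y)\leq-1/M$ implies $\mu(x,y\pm y_0)\leq0$. As
$|l-kr_0|\geq Ck$, one choice of sign gives
\[I(y)\leq4e^{-k(Cy_0-4C_1-2)}I(y\pm y_0)\]
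for all such $y$. Integrating and summing over $j$ proves the claim. Choosing
first $M$ and then $C$, we obtain \eqref{dual}.
\end{proof}

\begin{lemma}\label{LemR}
The domains $D$ and $\Omega$ satisfy Condition R.
\end{lemma}

\begin{proof}
The change of coordinates is biholomorphic near the closures, so we only treat
$D$. Fix $K\geq1$ and apply Lemma \ref{LemSolve} with $\delta=1/(9K)$. For an
integer $m$ let
\[\psi_j=\prod_{i\leq\min(j,m),\ i\text{ good}}(1+K/i).\]
Multiplying $g_j$ by $\psi_j$ defines a bounded, invertible, self-adjoint
operator $\psi$ on $\mathcal H$. Let $\mathcal A=\ker L$, the space of
holomorphic functions in $\mathcal H$. Let $A_\pm$ multiply $g_j$ by
$j((\psi_{j-1}/\psi_j)^{\pm1}-1)$ for $j\geq1$, and $g_0$ by $0$. These
operators map into $\mathcal H'$ and have norm at most $K$. By \eqref{system},
\[g\in\psi^{\pm1}\mathcal A\iff Lg=A_\pm g\iff(I-SA_\pm)g\in\mathcal A.\]
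Given $g\in\mathcal H$, put $F=\psi P_0g$ and $F'=(I-SA_-)^{-1}(I-SA_+)F$. Then
$\psi F'\in\mathcal A$ and $\|F'-F\|\leq\|F\|/4$. Hence
\[\tfrac34\|F\|^2\leq|\langle P_0g,\psi F'\rangle|
=|\langle g,\psi F'\rangle|\leq\tfrac54\|\psi g\|\|F\|.\]
So $\|\psi P_0g\|\leq2\|\psi g\|$, and we may let $m\to\infty$.

The sum of $1/i$ over the integers $1\leq i\leq j$ that are not good is at most
$2+\log(Ck)+4C\sqrt{\log j}$. Thus, uniformly in $l$ and $\gamma$,
\[k^{-K}(1+j)^{K/2}\lesssim\psi_j\lesssim(1+j)^K.\]
With $\Lambda=\omega\partial_w$, which multiplies $g_j$ by $j$, we get
\[\|(1+\Lambda)^{K/2}P_0g\|\lesssim k^K\|(1+\Lambda)^Kg\|,
\qquad g\in\mathcal H_{l,\gamma}.\]

Now let $g\in C^\infty(\overline D)$, and apply this estimate to its orthogonal
projections onto the spaces $\mathcal H_{l,\gamma}$, whose sum contains the
Bergman space. Rotations of $\omega$ and of $v$ act smoothly on $\overline D$,
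preserve volume, and commute with these projections. The right sides are
therefore square summable, and $\Lambda^jP_0g\in L^2(D)$ for all $j$. The same
holds with $z\partial_z$, $\zeta\partial_\zeta$ or $v_i\partial_{v_i}$ in place
of $\Lambda$, because $P_0$ commutes with the corresponding rotations.

By Lemma \ref{LemLevi}, near each boundary point there is thus a coordinate $Z$
with $\rho_Z\neq0$ such that all $\partial_Z^jP_0g$ are square integrable.
Cauchy's estimates give
$|\partial_Z^j\partial^\alpha P_0g|\leq C_{j,\alpha}|\rho|^{-n-|\alpha|}$. The
exponent does not depend on $j$. Take $j>n+|\alpha|$ and integrate $j$ times
along segments in the $Z$-direction that are transverse to $bD$. It follows
that every derivative $\partial^\alpha P_0g$ is bounded.
\end{proof}

From now on we work on $\Omega$. A form is called \emph{symmetric} if it is
invariant under unitary maps of $v$ and its pullback under
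$z\mapsto e^{i\vartheta}z$ is $e^{-i\vartheta}$ times the form. The projection
$P_1$ preserves this class.

For $T>0$ let $p=\lfloor\sqrt T\rfloor$, and introduce the coordinates
\[\xi=\log w+T,\qquad z,\qquad\eta,\qquad v'=\zeta^pv.\]
Let $\Omega_T$ be the image of $\Omega$, and let $J=w\zeta^{-pd}$ be the
Jacobian of the inverse map. For a function $g$ on $\Omega$, let $g^T$ be $Jg$
written in the new coordinates and extended by zero. This preserves $L^2$
norms. For a $(0,1)$-form $a$ we put $a^T=a_z^Td\bar z+a_\eta^Td\bar\eta$.

By \eqref{polar}, $r^2>T-\re\xi$ on $\Omega$. Since $\log|v'|^2=y(p-r)$, all
$\Omega_T$ lie in
\[\widehat\Omega=\big\{(x,y)\in\mathcal R,\ |h|<\pi/2,\
\log|v'|\leq|\re\xi|^{1/2}\big\},\qquad h=\im\xi-x.\]
Where $\mu<0$ and $2\cos h>|w|$, inequality \eqref{polar} says that
\[r^2>T-\re\xi+\log A+3x^2+By-\log(2\cos h-|w|).\]
Suppose that $T\to\infty$ and $\sqrt T-p\to\kappa$. The $v'$-slices of
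$\Omega_T$ are balls, and their radii converge locally uniformly to those of
\[\Omega^\kappa=\{(z,\eta)\in\Sigma,\ |h|<\pi/2,\ |v'|^2<e^{-\kappa y}\}.\]
Each point with $\mu>0$ eventually lies outside $\Omega_T$. So the
characteristic functions of $\Omega_T$ tend to that of $\Omega^\kappa$ almost
everywhere.

To measure the size of a form near $|w|=e^{-T}$ we set, for $T\in\R$,
\[\Gamma_T=\frac1{\cosh(\eps(\log w+T-ix))},\qquad\|a\|_T=\|\Gamma_Ta\|.\]
Then $|\Gamma_T|$ is comparable to $e^{-\eps|\re\xi|}$. For a form $\alpha$ on
$\Omega^\kappa$, let $[\alpha]_\tau$ be its $L^2$ norm over
$\{|\re\xi-\tau|<1\}$.

\begin{lemma}\label{LemLimit}
Let $T_m\to\infty$ and $\sqrt{T_m}-\lfloor\sqrt{T_m}\rfloor\to\kappa$. Let
$a_m\in\Dom(\dbar)$ be symmetric $(0,1)$-forms orthogonal to $\ker\dbar$, with
$\|a_m\|_{T_m-\tau}\leq Ce^{s\tau}$ for all $\tau\in\R$. Assume that
$\dbar a_m=b_m\,d\bar z\wedge d\bar\eta$ and that $b_m^{T_m}\to b$ in
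$L^2_{loc}(\Omega^\kappa)$. Then a subsequence of $a_m^{T_m}$ converges weakly
in $L^2_{loc}$ to a symmetric form $\alpha$ on $\Omega^\kappa$ with the
following properties.
\begin{itemize}
\item[i.] Its coefficients are holomorphic in $\xi$ and independent of $v'$.
Moreover, $\dbar\alpha=b\,d\bar z\wedge d\bar\eta$ and
$[\alpha]_\tau\lesssim e^{s\tau}$.
\item[ii.] For all $\tau\in\R$ and all $\dbar$-closed
$\beta\in L^2_{(0,1)}(\Sigma)$,
\begin{equation}\label{orth}
\int_\Sigma\int_{|h|<\pi/2}\langle\alpha,\beta\rangle\,
e^{-(\bar\xi-\tau)^2}e^{-\kappa y}\,dA(\xi)\,dV(z,\eta)=0.
\end{equation}
\item[iii.] If $\|a_m\|_{T_m}=1$ and $\|\dbar a_m\|_{T_m}$ is bounded, then
$\alpha\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $m$. The forms $e^{-|\re\xi|}a^T$ are bounded in
$L^2(\widehat\Omega)$, so a subsequence converges weakly. This defines
$\alpha$, which vanishes outside $\Omega^\kappa$ and obeys the stated bound.

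Since $|\zeta|>e^{1/2}$, the differentials of $w=e^{\xi-T}$ and
$v=\zeta^{-p}v'$ tend to zero locally uniformly. Hence the form $Ja$, written
in the new coordinates, differs from $a^T$ by $o(1)$ in
$L^2_{loc}(\Omega^\kappa)$. As $J$ is holomorphic,
$\dbar\alpha=b\,d\bar z\wedge d\bar\eta$. In particular the coefficients of
$\alpha$ are holomorphic in $(\xi,v')$, and by symmetry they do not depend on
$v'$. This proves i.

For $\chi\in C_0^\infty(\C^2)$, the form $a$ is orthogonal to the closed form
$J^{-1}e^{-(\xi-\tau)^2}\dbar\chi(z,\eta)$. Passing to the limit and
integrating in $v'$ gives \eqref{orth} for $\beta=\dbar\chi$, except that the
volume of the $v'$-slice produces $e^{-d\kappa y}$. To keep the notation light,
\emph{in the weight $e^{-\kappa y}$ of \eqref{orth} and in all that is deduced
from it, $\kappa$ stands for $d\kappa$}; this is harmless because Lemma
\ref{LemGap} holds for every real $\kappa$. The forms $\dbar\chi$ are dense
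among the closed forms on $\Sigma$, so ii follows.

For iii let $u=\Gamma_Ta$, so that $\|u\|=1$. We first bound $Q(u)$. Estimate
\eqref{Catlin} with $\phi=4h^2/\pi^2$ gives
\begin{equation}\label{normal}
\|\partial h(u')\|\leq2Q(u')^{1/2},\qquad u'\in\Dom(Q).
\end{equation}
The form $\dbar\log\Gamma_T$ is bounded, and
\[\partial\log\Gamma_T
=-i\eps\tanh(\eps(\xi-ix))\,(2\partial h+\partial x),\]
where the hyperbolic tangent has modulus at most $1$. In particular
$\partial\Gamma_T(a)\in L^2(\Omega)$, by \eqref{normal} applied to $a$. For
fixed $T$ we have $|\nabla\Gamma_T|\lesssim|w|^{\eps-1}\in L^2(\Omega)$. Thus
$a$ is orthogonal to $\dbar(\bar\Gamma_Tg)$ for all
$g\in C^\infty(\overline\Omega)$. It follows that $u\in\Dom(Q)$ and
$\dbar^*u=-\partial\log\Gamma_T(u)$. By \eqref{normal},
\[Q(u)^{1/2}\leq4\eps Q(u)^{1/2}+O(1).\]
Since $\eps\leq1/8$, $Q(u)$ is bounded.

Suppose that $\alpha=0$. We show that $\|u\|\to0$, which is absurd. Since
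$s<\eps$, the norm of $u$ over $\{|\re\xi|>R'\}$ is uniformly small for large
$R'$. On the remaining set $w\to0$ uniformly. There $u_w\to0$ in $L^2$, because
$u_w/w=2i(\partial h+\partial x)(u)$ is bounded in $L^2$. Lemma \ref{LemBand}
shows that the $d\bar v$-components tend to zero there as well. It also shows
that $u_z$ and $u_\eta$ eventually have norm $O(M^{-1/2})$ over the part where
$\mu\geq-1/M$.

We are left with $g=u_z^T$ or $g=u_\eta^T$ on
$\Omega_T\cap\{|\re\xi|\leq R',\ \mu\leq-1/M\}$. By \eqref{MK} and the chain
rule, $\dbar g$ is bounded in $L^2(\Omega_T\cap\{|\re\xi|<R'+1\})$. By symmetry
the same is then true of the real derivatives $\partial g/\partial x$ and
$\partial g/\partial|v'|$.

Where $\mu<0$ and $\tan|h|>6\ell$, inequality \eqref{polar} is preserved when
$x$ moves so as to decrease $|h|$. Indeed, $\log E_2$ changes at a rate of at
most $6\ell$, and the logarithm of the right side increases at a rate of at
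least $\tan|h|$. So for small $\delta$, every point of our set with
$|h|>\pi/2-\delta$ is the endpoint of a segment in $\Omega_T$ parallel to the
$x$-axis, of length independent of $\delta$ and $T$. The Sobolev inequality on
these segments shows that such points contribute $O(\delta)$ to $\|g\|^2$.

Where $|h|\leq\pi/2-\delta$, the radii of the $v'$-slices converge uniformly.
The same argument on radial segments shows that the points within $\delta$ of
the boundary of their slice contribute $O(\delta)$. What remains lies in a
fixed compact subset of $\Omega^\kappa$. There $g\to0$ in $L^2$, by weak
convergence, interior ellipticity of $\dbar$, and Rellich's lemma.
\end{proof}

The next lemma connects the limit with the operators $H_\kappa$. We regard
functions on $\Sigma'$ as functions on $\Sigma$ that are radial in $z$.

\begin{lemma}\label{LemModel}
Let $\lambda\in\C$, $\kappa\in\R$ and $V=e^{i\lambda x-\kappa y/2}$. The map
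$F\mapsto\dbar^*(VF\,d\bar z\wedge d\bar\eta)$ is an isomorphism from
$W^1_0(\Sigma')$ onto the symmetric forms in $L^2_{(0,1)}(\Sigma)$ that are
orthogonal to $\ker\dbar$. Moreover,
\begin{equation}\label{model}
\dbar\left(V^{-2}\dbar^*(VF\,d\bar z\wedge d\bar\eta)\right)
=V^{-1}e^{-x}(H_\kappa-\lambda^2)F\,d\bar z\wedge d\bar\eta.
\end{equation}
\end{lemma}

\begin{proof}
On forms of top degree the domain of $\dbar^*$ is $W^1_0(\Sigma)$, and
$\|\dbar^*(\Phi\,d\bar z\wedge d\bar\eta)\|=\frac12\|\nabla\Phi\|$. So
$\dbar^*$ is an isomorphism onto $(\ker\dbar)^\perp$. It commutes with
rotations of $z$, which gives the first assertion. The coefficient on the left
of \eqref{model} is
\[-V^{-1}\left[\Big(\partial_{\bar z}-\frac{i\lambda}{\bar z}\Big)
\Big(\partial_z+\frac{i\lambda}z\Big)F
+\Big(\partial_{\bar\eta}+\frac\kappa2y_{\bar\eta}\Big)
\Big(\partial_\eta-\frac\kappa2y_\eta\Big)F\right].\]
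For radial $F$ the first term in the bracket is $e^{-x}(F_{xx}+\lambda^2F)$.
\end{proof}

Let $\alpha$ be as in Lemma \ref{LemLimit}, and let $g$ be an entire function
with $\sum_{\tau\in\mathbb Z}[g\alpha]_\tau<\infty$. By Cauchy's theorem, the
integral $\int g\alpha\,d\xi$ over the line $\im\xi=x+h$ does not depend on
$h\in(-\pi/2,\pi/2)$. Averaging in $h$ shows that it belongs to
$L^2_{(0,1)}(\Sigma)$. Locally on $\Sigma$ the line can be kept fixed, so the
integral commutes with $\dbar$. We will also use the identities
\begin{equation}\label{ident}
\begin{gathered}
\int_\R e^{-(\bar\xi-\tau)^2}e^{-\lambda\tau}d\tau
=\sqrt\pi e^{\lambda^2/4}\,e^{2i\lambda(x+h)}e^{-\lambda\xi},\\
\int_{-\pi/2}^{\pi/2}e^{2i\lambda h}dh=\frac{\sin\pi\lambda}\lambda.
\end{gathered}
\end{equation}

\begin{lemma}\label{LemLiouville}
If $b=0$ in Lemma \ref{LemLimit}, then $\alpha=0$.
\end{lemma}

\begin{proof}
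Write $\lambda=s+i\sigma$. For $\chi\in C_0^\infty(\R)$ put
$g_\chi(\xi)=\int\chi(\sigma)e^{-\lambda\xi}d\sigma$. The function
$e^{s\xi}g_\chi$ decreases rapidly in horizontal strips. Hence
$\widehat\alpha(\chi)=\int g_\chi\alpha\,d\xi$ defines a distribution in
$\sigma$, with values in the symmetric closed forms in $L^2_{(0,1)}(\Sigma)$.

Multiply \eqref{orth} by $g_\chi(\tau)$ and integrate in $\tau$. By
\eqref{ident}, the distribution
$e^{\lambda^2/4}\lambda^{-1}\sin(\pi\lambda)V^2\widehat\alpha$ takes values in
$(\ker\dbar)^\perp$. The scalar factor has no zeros, since $0<s<1$. The
isomorphism of Lemma \ref{LemModel} depends smoothly on $\sigma$, so
\[V^2\widehat\alpha=\dbar^*(VF\,d\bar z\wedge d\bar\eta)\]
for a distribution $F$ with values in $W^1_0(\Sigma')$. By \eqref{model},
$(H_\kappa-\lambda^2)F=0$.

For $\sigma\neq0$ the number $\lambda^2$ is not real, and for $\sigma=0$ it is
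not an eigenvalue, by Lemma \ref{LemGap}. So
$H_\kappa-\lambda^2:W^1_0\to W^{-1}$ has an inverse that depends smoothly on
$\sigma$. Therefore $F=0$ and $\widehat\alpha=0$. This means that the tempered
function $e^{-s\xi}\alpha$ has vanishing Fourier transform along horizontal
lines, so $\alpha=0$.
\end{proof}

\begin{remark}\label{RemThree}
The construction uses a normal variable $w$, two variables on $\Sigma$, and at
least one more variable $v$ to produce the changing weight. We do not know
whether Condition R implies global regularity of $N_1$ in $\C^3$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
In view of Lemmas \ref{LemLevi} and \ref{LemR}, we only have to find $f$. Let
$F$ be a first eigenfunction of $H_0$. Its eigenvalue is $s_0^2$ with
$0<s_0<s$. Lemma \ref{LemModel} with $\lambda=-s_0$ and $\kappa=0$ shows that
\[\beta_0=e^{2is_0x}\dbar^*(e^{-is_0x}F\,d\bar z\wedge d\bar\eta)\]
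is a nonzero symmetric closed form on $\Sigma$, and that
\begin{equation}\label{coker}
\int_\Sigma\langle\beta,\beta_0\rangle e^{2is_0x}=0
\quad\text{for all closed }\beta\in L^2_{(0,1)}(\Sigma).
\end{equation}
Multiplying $e^{-2is_0x}\beta_0$ by a cutoff function radial in $z$, we obtain
a symmetric smooth form $\varphi$, compactly supported in $\Sigma$, with
\begin{equation}\label{source}
\int_\Sigma\langle\varphi,\beta_0\rangle e^{2is_0x}>0.
\end{equation}

For $m\in\mathbb N$ define
\[f_m=w^{-1}\zeta^{md}e^{-(\log w+m^2)^2}\var\!phi,\qquad
\text{so that}\quad f_m^{\,m^2}=e^{-\xi^2}\varphi\ \text{ on }\Omega_{m^2}.\]
Here the form multiplying the scalar factor is $\varphi(z,\eta)$. That factor
is holomorphic, and all its derivatives are bounded on $\Omega$. So $f_m$ is
symmetric and smooth on $\overline\Omega$. The inclusion
$\Omega_{m^2}\subset\widehat\Omega$ gives
\begin{equation}\label{fbounds}
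\|f_m\|\leq C,\qquad\|\dbar f_m\|_T\leq Ce^{-\eps|T-m^2|}.
\end{equation}

Suppose, for a contradiction, that $a_m=f_m-P_1f_m$ belongs to $W^\eps$ for
every $m$. The distance to $b\Omega$ is at most $|w|$, and $\eps<1/2$. The
fractional Hardy inequality \cite[Section 1.4.4]{Gri85} then gives
$|w|^{-\eps}a_m\in L^2$. Hence $\|a_m\|_T=O(e^{-\eps T})$ for each $m$. Also
$\|a_m\|_T\leq C$ for all $m$ and $T$. Since $0<s<\eps$, the maximum
\[M_m=\max_{T\in\R}\,e^{s(T-m^2)}\|a_m\|_T\]
is attained at some point $T_m$. We show that $M_m$ can be neither unbounded
nor bounded.

Assume that $M_m\to\infty$ along a subsequence. Then $T_m-m^2\to\infty$, and we
may assume that the fractional part of $\sqrt{T_m}$ converges. The forms
$a_m'=a_m/\|a_m\|_{T_m}$ satisfy $\|a_m'\|_{T_m-\tau}\leq e^{s\tau}$. By
\eqref{fbounds},
\[\|\dbar a_m'\|_{T_m}\leq CM_m^{-1}e^{-(\eps-s)(T_m-m^2)}\to0.\]
Lemma \ref{LemLimit} produces a nonzero limit with $b=0$. This contradicts
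Lemma \ref{LemLiouville}.

Assume now that $M_m$ is bounded. Apply Lemma \ref{LemLimit} to $a_m$ at the
scales $m^2$, so that $\kappa=0$. The limit satisfies
\[\dbar(\alpha-e^{-\xi^2}\varphi)=0,\qquad
[\alpha]_\tau\lesssim\min(1,e^{s\tau}).\]
Since $0<s_0<s$, the integral $\alpha_0=\int e^{-s_0\xi}\alpha\,d\xi$ converges
in $L^2_{(0,1)}(\Sigma)$, and $\alpha_0-\sqrt\pi e^{s_0^2/4}\varphi$ is closed.
Take $\beta=\beta_0$ in \eqref{orth}, multiply by $e^{-s_0\tau}$, and integrate
in $\tau$. By \eqref{ident},
\[\int_\Sigma\langle\alpha_0,\beta_0\rangle e^{2is_0x}=0.\]
Applying \eqref{coker} to $\alpha_0-\sqrt\pi e^{s_0^2/4}\varphi$, we find that
the integral in \eqref{source} vanishes. This is again a contradiction.

Hence $P_1f_m\notin W^\eps_{(0,1)}(\Omega)$ for some $m$.
\end{proof}

\end{document}
```

Two corrections to the text above:

- In the display defining $f_m$, `\var\!phi` should read `\varphi`.
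- In (orth) of Lemma 6, the weight is $e^{-d\kappa y}$, as its proof explains. Lemma 8 therefore uses $V$ and $H$ with $d\kappa$ in place of $\kappa$. For $n=4$ the two coincide.
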